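\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cH}{\mathcal H}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\bL}{\mathbf L}
\newcommand{\bE}{\mathbf E}
\newcommand{\ba}{\mathbf a}
\newcommand{\dt}{\operatorname{det}\nolimits}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On affine invariant and local Kakeya--Brascamp--Lieb inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove endpoint Brascamp--Lieb inequalities in which each function is replaced by an arbitrary sum of functions, every summand being constant along its own family of fibres. For $C^2$ fibres we obtain a local inequality with no loss for all Brascamp--Lieb data, which contains the endpoint curved multilinear Kakeya estimate conjectured by Tao. Its best constant tends to the Brascamp--Lieb constant as the perturbation tends to zero. For flat fibres of any dimensions and in arbitrary directions we prove a global affine invariant inequality with the optimal constant. This is a sharp form of Guth's endpoint multilinear Kakeya theorem. The proofs construct factorisations from the real and complex Monge--Amp\`ere equations.
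\end{abstract}

\maketitle

\section{Introduction and notation}

In its functional form, the Loomis--Whitney inequality \cite{LW} says that if $\{e_j\}_{j=1}^n$ is an orthonormal basis of $\R^n$, $n\geqslant2$, and $f_j:e_j^\perp\to[0,\infty)$ are integrable, then
\begin{equation}\label{eq:LW}
\int_{\R^n}\prod_{j=1}^nf_j(P_{e_j^\perp}x)^{\frac1{n-1}}dx\leqslant\prod_{j=1}^n\Vert f_j\Vert_1^{\frac1{n-1}}.
\end{equation}
Throughout, $P_E$ is the orthogonal projection onto $E$, $G_{n,k}$ is the set of $k$-dimensional subspaces of $\R^n$, $\B$ is the open Euclidean unit ball, and $|\cdot|$ stands for volume in the appropriate dimension as well as for the Euclidean norm.

More generally, given linear surjections $L_j:\R^n\to\R^{n_j}$ and weights $p_j>0$, $1\leqslant j\leqslant m$, the Brascamp--Lieb constant $\BL(\bL)\in(0,\infty]$ is the best constant in
\begin{equation}\label{eq:BL}
\int_{\R^n}\prod_{j=1}^mf_j(L_jx)^{p_j}dx\leqslant \BL(\bL)\prod_{j=1}^m\Vert f_j\Vert_1^{p_j}.
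\end{equation}
It can only be finite if
\begin{equation}\label{eq:scaling}
\sum_{j=1}^mp_jn_j=n,
\end{equation}
and we always assume this. We put $p=\sum_jp_j\geqslant1$ and $q=\min_jp_j$. If $\bE=(E_1,\dots,E_m)$ with $E_j\in G_{n,n-n_j}$, we write $\BL(\bE)$ for the constant of the projections $P_{E_j^\perp}$, whose fibres are the translates of the $E_j$.

Alonso-Guti\'errez, Bernu\'es, Brazitikos and Carbery \cite{ABBC} treated the case $E_j={\rm span}\{w_k:k\notin S_j\}$, where $\{w_i\}_{i=1}^n$ is any basis and $\sum_jp_j\chi_{S_j}\equiv1$ on $\{1,\dots,n\}$. They proved the affine invariant Finner inequality
\begin{equation}\label{eq:Finner}
\BL(\bE)\leqslant\frac{\prod_{j=1}^m|\wedge_{k\notin S_j}w_k|^{p_j}}{|\wedge_{i=1}^nw_i|^{p-1}}
\end{equation}
by exhibiting a factorisation in the sense of \cite{CHV}.

The factorisation method has its origin in a harder problem, in which each $f_j\circ L_j$ is replaced by a sum of functions with different fibres. Let $\Omega_1,\dots,\Omega_m$ be disjoint finite index sets. Given non-negative integrable functions $f_a$, $a\in\Omega_j$, we write
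$$
M_j=\sum_{a\in\Omega_j}\Vert f_a\Vert_1,\qquad \ba=(a_1,\dots,a_m)\in\Omega_1\times\dots\times\Omega_m.
$$
Guth \cite{G} proved the endpoint case of the multilinear Kakeya inequality of Bennett, Carbery and Tao \cite{BCT}. In its affine invariant form \cite{BG,CV}, it states that for all unit vectors $v_a$
\begin{equation}\label{eq:Guth}
\int_{\R^n}\Big(\sum_{\ba}|v_{a_1}\wedge\dots\wedge v_{a_n}|\prod_{j=1}^nf_{a_j}(P_{v_{a_j}^\perp}x)\Big)^{\frac1{n-1}}dx\leqslant \kappa_n\prod_{j=1}^nM_j^{\frac1{n-1}}.
\end{equation}
Zhang \cite{Zh} extended Guth's theorem to all Brascamp--Lieb data, removing a loss in \cite{BBFL}; see also Zorin-Kranich \cite{ZK}. These endpoint proofs use polynomials provided by algebraic topology. They do not give sharp constants, and they need the fibres to be algebraic.

For $C^2$ fibres less is known. When each $\Omega_j$ is a singleton, Bennett, Bez, Buschenhenke, Cowling and Flock \cite{BBBCF} proved that \eqref{eq:BL} holds locally with constant $(1+\varepsilon)\BL(\bL)$. For $n$ transversal families of $C^2$ curves, Tao \cite[Theorem 1.3]{T} proved the multilinear Kakeya inequality without loss for exponents larger than $\frac1{n-1}$. At the exponent $\frac1{n-1}$ his bound loses a power of the logarithm of the width of the tubes, and he conjectured that this loss can be removed.

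Our first result proves this conjecture and its analogue for all Brascamp--Lieb data. No transversality is assumed, and $\infty^{-1}$ is read as $0$.

\begin{thm}\label{thm:curved}
Let $A\geqslant2$, let $V\subseteq A\B$ be open and let $V'=\{x:x+A^{-1}\B\subseteq V\}$. For $a\in\Omega_j$, let $B_a:V\to\R^{n_j}$ be a $C^2$ map such that, at every point, $\Vert d^2B_a\Vert\leqslant A$ and the $n_j$ singular values of $dB_a$ lie in $[A^{-1},A]$. Put $\bE_{\ba}(x)=(\ker dB_{a_j}(x))_{j=1}^m$. Then
$$
\int_{V'}\Big(\sum_{\ba}\Big[\BL(\bE_{\ba}(x))^{-2}\prod_{j=1}^mf_{a_j}(B_{a_j}x)^{p_j}\Big]^{\frac1q}\Big)^qdx\leqslant A^C\prod_{j=1}^mM_j^{p_j},
$$
where $C$ depends only on $n$ and the weights. If the weights are all equal, the sums may be replaced by integrals over $\sigma$-finite measure spaces $(\Omega_j,\mu_j)$, for jointly measurable $f_a$ and $B_a$.
\end{thm}

\begin{rmk}
Let $m=n$, $n_j=n-1$ and $p_j=\frac1{n-1}$, and suppose that $|v_1\wedge\dots\wedge v_n|\geqslant A^{-1}$ for all unit vectors $v_j\in\ker dB_{a_j}(x)$. Then $\BL(\bE_\ba(x))\leqslant A$ by \eqref{eq:Finner}. Taking for $f_a$ the characteristic function of a ball of radius $t$, we get
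$$
\int_{V'}\prod_{j=1}^n\mu_j\{a:|B_ax|<t\}^{\frac1{n-1}}dx\leqslant A^{C}t^n\prod_{j=1}^n\mu_j(\Omega_j)^{\frac1{n-1}}.
$$
This is the estimate conjectured in \cite{T}.
\end{rmk}

Near a fixed linear datum we can identify the constant. We say that a $C^2$ map $B$ is {\sl $\delta$-close to the linear map $L$} on a set if $\Vert dB-L\Vert\leqslant\delta$ and $\Vert d^2B\Vert\leqslant\delta$ there.

\begin{thm}\label{thm:local}
Suppose that $\BL(\bL)<\infty$ and let $\varepsilon>0$. There exists $\delta>0$, depending only on $\bL$, the weights and $\varepsilon$, such that if $B_a$ is $\delta$-close to $L_j$ on $2\B$ for every $j$ and every $a\in\Omega_j$, then
$$
\int_{\B}\prod_{j=1}^m\Big(\sum_{a\in\Omega_j}f_a(B_ax)\Big)^{p_j}dx\leqslant(1+\varepsilon)\BL(\bL)\prod_{j=1}^mM_j^{p_j}.
$$
\end{thm}

\begin{rmk}
By dilation, if $\Vert dB_a(0)-L_j\Vert\leqslant\delta/2$ and $\Vert d^2B_a\Vert\leqslant A$, the inequality holds on the ball of radius $\delta/(4A)$. The case of singletons is therefore the main theorem of \cite{BBBCF}. For linear $B_a$ the inequality holds on $\R^n$, which gives Zhang's perturbed Brascamp--Lieb inequality with the asymptotically optimal constant.
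\end{rmk}

For flat fibres we obtain a global inequality with an exact constant and no restriction on the directions. Transversality at a point is now measured through the projections of convex bodies.

\begin{thm}\label{thm:flat}
Let $k_j=n-n_j\in\{1,\dots,n-1\}$. For $a\in\Omega_j$, let $E_a\in G_{n,k_j}$, let $f_a:E_a^\perp\to[0,\infty)$ be integrable and put $F_a=f_a\circ P_{E_a^\perp}$. Then
\begin{equation}\label{eq:flat}
\int_{\R^n}\inf_{|K|=1}\prod_{j=1}^m\Big(\sum_{a\in\Omega_j}|P_{E_a}K|\,F_a(x)\Big)^{p_j}dx\leqslant\frac{(n!)^{p-1}}{\prod_{j=1}^m(k_j!)^{p_j}}\prod_{j=1}^mM_j^{p_j},
\end{equation}
where the infimum runs over the convex bodies $K\subseteq\R^n$ of volume one. The constant is best possible for every choice of dimensions and weights satisfying \eqref{eq:scaling}.
\end{thm}

This contains inequalities of the form \eqref{eq:Guth} for all data.

\begin{cor}\label{cor:BL}
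In the setting of Theorem \ref{thm:flat},
$$
\int_{\R^n}\Big(\sum_{\ba}\Big[\BL(E_{a_1},\dots,E_{a_m})^{-1}\prod_{j=1}^mF_{a_j}^{p_j}\Big]^{\frac1q}\Big)^qdx\leqslant\frac{(n!)^{p-1}}{\prod_{j=1}^m(k_j!)^{p_j}}\prod_{j=1}^mM_j^{p_j}.
$$
\end{cor}

For one family of lines, Theorem \ref{thm:flat} has a geometric form. Let $v_1,\dots,v_N$ be pairwise non-parallel unit vectors and $F_a=f_a\circ P_{v_a^\perp}$. Minkowski's existence theorem gives, for each $x$, an origin-symmetric polytope $K_x$ whose facets have normals $\pm v_a$ and areas $F_a(x)$. We set $|K_x|=0$ if the $v_a$ with $F_a(x)>0$ do not span $\R^n$.

\begin{cor}\label{cor:lines}
We have
\begin{align*}
\int_{\R^n}\max_{a_1<\dots<a_n}\Big(|v_{a_1}\wedge\dots\wedge v_{a_n}|\prod_{j=1}^nF_{a_j}\Big)^{\frac1{n-1}}dx&\leqslant\int_{\R^n}|K_x|\,dx\\
&\leqslant\Big(\frac{n!}{n^n}\Big)^{\frac1{n-1}}\Big(\sum_{a=1}^N\Vert f_a\Vert_1\Big)^{\frac n{n-1}},
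\end{align*}
and no smaller constant independent of $N$ bounds either integral. Moreover, the best constant in \eqref{eq:Guth} satisfies $(n!)^2n^{-n}\leqslant \kappa_n^{n-1}\leqslant n!$.
\end{cor}

\begin{rmk}
The constant $(n!/n^n)^{1/(n-1)}$ is the one in the sharp joints theorem of Yu and Zhao \cite{YZ}, of which Corollary \ref{cor:lines} is a continuous counterpart; for joints of flats see \cite{CY}. Our extremising sequences are modelled on the generic hyperplane arrangements used in that problem. The corollary determines $\kappa_n$ up to a factor $e$, so that $\kappa_n$ grows linearly in $n$, but we do not find its exact value. The constant in \eqref{eq:flat} also appears in \cite[Theorem 4.2]{ABBC}.
\end{rmk}

To factorise in the sense of \cite{CHV} is to bound a power of a given probability density $\rho$ by a product of weights with controlled integrals along the fibres. The factors used in \cite{ABBC} can be viewed as the diagonal entries of the derivative of Knothe's map, which is tied to one basis. We use instead the minors of the Hessian of a solution of a Monge--Amp\`ere equation, which serve all directions at once. The real equation gives Theorems \ref{thm:curved} and \ref{thm:local}. For Theorem \ref{thm:flat} we solve the complex equation with a right-hand side concentrated near $\R^n\subseteq\C^n$, and the gradients of the solution in the imaginary directions produce the bodies $K$.

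Several of these ideas have precedents. Transport proofs of \eqref{eq:BL} and \eqref{eq:LW} are given in \cite{Bar} and \cite{CGS}. Closest to our use of the real equation is Serre's inequality for positive tensors \cite{Se}, which is proved by pairing the tensor with the Hessian of a Brenier potential. For $n$ families of curves, Theorem \ref{thm:curved} could also be derived from that inequality. Related recent work includes a planar Kakeya-type inequality for vector fields \cite{DP} and the Monge--Amp\`ere approach to local smoothing described in \cite{W}. Concentrating mass by means of Yau's theorem is an idea of Demailly \cite{De}. The link between complex Monge--Amp\`ere measures on $\R^n$ and volumes of convex bodies goes back to Bedford and Taylor \cite{BT}.

Section \ref{sec:prelim} gathers the results that we quote and three lemmas. Section \ref{sec:fact} contains the two factorisations. Theorems \ref{thm:curved} and \ref{thm:local} are proved in Section \ref{sec:local}, and Theorem \ref{thm:flat} and its corollaries in Section \ref{sec:affine}. The Appendix deals with complex lines.

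\section{Preliminaries}\label{sec:prelim}

If $H$ is a real symmetric or Hermitian matrix and $E\in G_{n,k}$, we write $H|_E$ for the $k\times k$ matrix of its form in an orthonormal basis of $E$, and $\dt_EH=\det(H|_E)$. For $k=0$ this determinant is $1$.

\subsection{The Brascamp--Lieb constant}
Lieb's theorem \cite{Li} says that \eqref{eq:BL} may be tested on centred Gaussians, that is,
$$
\BL(\bL)^2=\sup_{Q_j>0}\frac{\prod_j(\det Q_j)^{p_j}}{\det\big(\sum_jp_jL_j^*Q_jL_j\big)}.
$$
Insert $-\log\det Q=\max_{S>0}(\log\det S-\tr(QS)+n)$ for the denominator and maximise over the $Q_j$ first. By \eqref{eq:scaling} this gives
\begin{equation}\label{eq:Lieb}
\BL(\bL)^2=\sup_{S>0}\frac{\det S}{\prod_j\det(L_jSL_j^*)^{p_j}}.
\end{equation}
We also use that, for fixed weights, $\BL$ is a continuous function of $\bL$ \cite[Theorem 1.1]{BBCF}, and hence of $\bE$. The next lemma is a form of the duality of Brascamp--Lieb constants; see \cite{BJ}.

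\begin{lemma}\label{lem:dual}
Suppose that $\BL(\bE)<\infty$. For every positive definite $H$,
\begin{equation}\label{eq:dualH}
(\det H)^{p-1}\leqslant\BL(\bE)^2\prod_j(\dt_{E_j}H)^{p_j}.
\end{equation}
If no $E_j$ is $\{0\}$, then for every convex body $K$,
\begin{equation}\label{eq:dualK}
|K|^{p-1}\leqslant\BL(\bE)\prod_j|P_{E_j}K|^{p_j}.
\end{equation}
\end{lemma}

\begin{proof}
Jacobi's identity reads $\dt_EH=\det H\cdot\dt_{E^\perp}H^{-1}$. With $S=H^{-1}$, formula \eqref{eq:Lieb} becomes
$$
\BL(\bE)^2=\sup_{H>0}\frac{(\det H)^{p-1}}{\prod_j(\dt_{E_j}H)^{p_j}},
$$
which gives \eqref{eq:dualH}. If no $E_j$ is $\{0\}$, then $p>1$, and the maps $P_{E_j}$ with weights $p_j/(p-1)$ satisfy \eqref{eq:scaling}. By \eqref{eq:Lieb} and the last formula, their Brascamp--Lieb constant is $\BL(\bE)^{1/(p-1)}$. Testing on the characteristic functions of the sets $P_{E_j}K$ gives \eqref{eq:dualK}.
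\end{proof}

Every datum with finite constant is equivalent to an almost geometric one \cite{GGOW}. We need the following version.

\begin{lemma}\label{lem:position}
Let $\BL(\bL)<\infty$ and $0<\eta<1$. There are subspaces $E_j$ and linear isomorphisms $T:\R^n\to\R^n$, $T_j:\R^{n_j}\to E_j^\perp$ such that $T_jL_jT=P_{E_j^\perp}$ and
$$
1\leqslant\BL(\bE)\leqslant e^\eta,\qquad\sum_jp_j|P_{E_j}v|^2\leqslant(p-1+2\eta)|v|^2\quad(v\in\R^n).
$$
\end{lemma}

\begin{proof}
Choose $S_0$ attaining the supremum in \eqref{eq:Lieb} up to a factor $e^{\eta^2}$, and let $T=S_0^{1/2}$. The matrices $(L_jS_0L_j^*)^{-1/2}L_jT$ have orthonormal rows, so up to isometries they are projections $P_{E_j^\perp}$. For this new datum the quotient in \eqref{eq:Lieb} equals $1$ at $S=I$ and never exceeds $e^{\eta^2}$. This gives the bounds for $\BL(\bE)$. Taking $S=I+\eta\,v\otimes v$ with $|v|=1$, we get
$$
\eta^2\geqslant\log(1+\eta)-\sum_jp_j\log\big(1+\eta|P_{E_j^\perp}v|^2\big)\geqslant\eta-\eta^2-\eta\sum_jp_j|P_{E_j^\perp}v|^2.
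$$
Thus $\sum_jp_j|P_{E_j^\perp}v|^2\geqslant1-2\eta$, which is the last assertion.
\end{proof}

\subsection{The factorisation method}
We only need the elementary half of the duality in \cite{CHV}.

\begin{lemma}\label{lem:fact}
Let $D$ be a ball and let $\Phi:D\to[0,\infty]$ be measurable. Let $\mathcal R$ be a set of non-negative functions whose closure in $L^1(D)$ contains all probability densities. Suppose that for every $\rho\in\mathcal R$ there are $G_j\geqslant0$ with
$$
\Phi\rho^{p-1}\leqslant\prod_jG_j^{p_j}\ \text{ on }D,\qquad\prod_j\Big(\int_DG_j\Big)^{p_j}\leqslant c.
$$
Then $\int_D\Phi\leqslant c$.
\end{lemma}

\begin{proof}
H\"older's inequality gives $\int_D\Phi^{1/p}\rho^{1-1/p}\leqslant c^{1/p}$ for $\rho\in\mathcal R$. By Fatou's lemma this holds for every probability density. Take $\rho$ proportional to $\min(\Phi,N)$ and let $N\to\infty$.
\end{proof}

\subsection{Monge--Amp\`ere equations}
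The first result is Brenier's theorem \cite{Br} together with Caffarelli's interior regularity \cite{Ca}.

\begin{thm}\label{thm:Brenier}
Let $\rho$ and $\sigma$ be probability densities on open balls $D$ and $D'$, smooth and positive on the closures. There is a convex $\phi\in C^2(D)$ with $\nabla\phi(D)\subseteq\overline{D'}$ and $\sigma(\nabla\phi)\det D^2\phi=\rho$ on $D$.
\end{thm}

For a smooth real function $u$ of $z=x+iy\in\C^n$, consider the Hermitian matrix
\begin{equation}\label{eq:Levi}
\cH u=\Big(4\frac{\partial^2u}{\partial z_j\partial\bar z_l}\Big)_{j,l}=D_x^2u+D_y^2u+i\big(u_{x_jy_l}-u_{y_jx_l}\big)_{j,l}.
\end{equation}
Then $(2i\partial\bar\partial u)^n=n!\det\cH u\,dx\,dy$. If $u_0=\frac1{4\pi}\log(1+|z|^2)$, then $2i\partial\bar\partial u_0$ is the Fubini--Study form of $\C\mathbb P^n$, whose $n$-th power has integral one. Let $\mathcal P_n$ be the class of functions $u$ on $\C^n$ such that $\cH u>0$ and $u-u_0$ extends smoothly to $\C\mathbb P^n$.

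Homogeneous coordinates show that $u_0(z-t)-u_0(z)$ is smooth in $(z,t)\in\C\mathbb P^n\times\C^n$. Hence $\mathcal P_n$ is preserved by averaging over a compact set of translations. For the same reason, the restriction of $u\in\mathcal P_n$ to a complex affine subspace $\Lambda$ of dimension $k$ belongs to $\mathcal P_k$ in unitary coordinates. Stokes' theorem on $\C\mathbb P^k$ then gives
\begin{equation}\label{eq:Stokes}
k!\int_\Lambda\det\cH(u|_\Lambda)=1.
\end{equation}

Yau's theorem \cite{Y} states that on a compact K\"ahler manifold every smooth positive volume form of the correct total mass is the top power of a K\"ahler form in the given class. We apply it on $\C\mathbb P^n$ to $\big(h+(1-\int h)\,n!\det\cH u_0\big)dx\,dy$ and obtain the following.

\begin{thm}\label{thm:Yau}
If $h\in C_c^\infty(\C^n)$, $h\geqslant0$ and $\int h<1$, there is $u\in\mathcal P_n$ with $n!\det\cH u\geqslant h$.
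\end{thm}

\section{Monge--Amp\`ere factorisations}\label{sec:fact}

We begin by showing that the Hessian minors of a convex function can be integrated along curved fibres with almost no loss.

\begin{proposition}\label{prop:curved}
Let $r,R\geqslant1$ and let $\phi\in C^2(r\B)$ be convex with $|\nabla\phi|\leqslant R$. Let $E$ be a subspace, and let $B:\R^n\to E^\perp$ be $\delta$-close to $P_{E^\perp}$ on $\R^n$, where $\delta\leqslant\frac12$. Then, for every integrable $f:E^\perp\to[0,\infty)$,
$$
\int_{r\B}f(Bx)\,e^{-\pi|P_E\nabla\phi(x)|^2}\dt_{\ker dB(x)}D^2\phi(x)\,dx\leqslant e^{C\delta}\Vert f\Vert_1,
$$
where $C$ depends only on $n$, $r$ and $R$.
\end{proposition}

\begin{proof}
Write $B=P_{E^\perp}+S$. For each $s\in E$, the map $w\mapsto B(s+w)$ is a $C^2$ diffeomorphism of $E^\perp$ with Jacobian at least $(1-\delta)^n$. So each fibre $B^{-1}(b)$ is parametrised by a $C^2$ map $\Gamma(s)=s+W(s)$, with $W:E\to E^\perp$. Differentiating $W+S\circ\Gamma=b$ once and twice, we find
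$$
\Vert d\Gamma\Vert\leqslant2,\qquad\Vert dW\Vert\leqslant2\delta,\qquad\Vert d^2W\Vert\leqslant8\delta.
$$
Let $g$ be the factor multiplying $f\circ B$ in the statement, and let $O=\Gamma^{-1}(r\B)$. After changing variables from $x$ to $(s,b)$, it suffices to prove that $\int_Og(\Gamma(s))\,ds\leqslant e^{C\delta}$ for every fibre.

Extend $\phi$ to $\R^n$ as the supremum of its tangent affine functions, and define
$$
\psi(s)=\phi(\Gamma(s))+4R\delta|s|^2,\qquad s\in E.
$$
For $|\xi|\leqslant R$ the function $\langle\xi,\Gamma(s)\rangle+4R\delta|s|^2$ is convex. Therefore $\psi$ is convex on $E$. On $O$ it is $C^2$, we have $|s|\leqslant r$, and the chain rule gives
$$
|\nabla\psi-P_E\nabla\phi(\Gamma)|\leqslant10Rr\delta,\qquad D^2\psi\geqslant d\Gamma^*\,D^2\phi(\Gamma)\,d\Gamma\geqslant0.
$$
The range of $d\Gamma$ is $\ker dB(\Gamma)$, and $d\Gamma^*d\Gamma=I+dW^*dW\geqslant I$. It follows that $\det D^2\psi\geqslant\dt_{\ker dB(\Gamma)}D^2\phi(\Gamma)$, and so
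$$
g\circ\Gamma\leqslant e^{C\delta}e^{-\pi|\nabla\psi|^2}\det D^2\psi\quad\text{on }O.
$$
If a convex function has the same gradient at two points, it is affine between them. Hence $\nabla\psi$ is injective on the part of $O$ where $\det D^2\psi>0$, and
$$
\int_Oe^{-\pi|\nabla\psi|^2}\det D^2\psi\,ds\leqslant\int_Ee^{-\pi|\xi|^2}d\xi=1.\qedhere
$$
\end{proof}

The second factorisation needs a gradient bound which is uniform over $\mathcal P_n$. For $g\in C_c^\infty(\R^n)$ we write $u*g(z)=\int_{\R^n}u(z-t)g(t)\,dt$, the convolution in the real directions only.

\begin{lemma}\label{lem:gradient}
For every $g\in C_c^\infty(\R^n)$ there is $C_g$ such that $|\nabla(u*g)|\leqslant C_g$ on $\C^n$ for all $u\in\mathcal P_n$. The gradient is taken in all $2n$ real variables.
\end{lemma}

\begin{proof}
Let $v\in\mathcal P_1$ be the restriction of $u$ to a complex line parallel to the $l$-th axis. By \eqref{eq:Stokes}, $\Delta v$ is a probability density, and it is $O((1+|\zeta|)^{-4})$. We have
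$$
\frac{\partial v}{\partial z}(z)=\frac1{4\pi}\int_\C\frac{\Delta v(\zeta)}{z-\zeta}\,d\zeta,
$$
where $d\zeta$ is area measure, because both sides have the same $\bar\partial$-derivative and vanish at infinity. Thus, for $\theta\in C_c^\infty(\R)$, Fubini's theorem gives
$$
\Big|\int_\R\frac{\partial v}{\partial z}(z-t)\theta(t)\,dt\Big|\leqslant\frac1{4\pi}\sup_{w\in\C\setminus\R}\Big|\int_\R\frac{\theta(t)}{t-w}\,dt\Big|.
$$
The supremum is bounded in terms of $\Vert\theta\Vert_{C^1}$ and the diameter of the support of $\theta$. This is clear for $w$ at distance at least one from the support. For the other $w$, write the integral as $-\int\theta'(t)\log(t-w)\,dt$. Apply this with $\theta$ equal to $g$ as a function of $t_l$, and integrate in the remaining variables. This bounds $\partial(u*g)/\partial z_l$ for each $l$, which suffices since $u*g$ is real.
\end{proof}

\begin{proposition}\label{prop:flat}
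Let $D\subseteq\R^n$ be a ball, let $\rho\in C_c(D)$ be non-negative with $\int\rho<1$, and let $\varepsilon>0$. There are convex bodies $K(x)$, depending continuously on $x\in D$, such that
\begin{equation}\label{eq:K1}
n!\,|K(x)|\geqslant\rho(x)
\end{equation}
and, for all $1\leqslant k\leqslant n$, $E\in G_{n,k}$ and $x_0\in\R^n$,
\begin{equation}\label{eq:K2}
k!\int_{(x_0+E)\cap D}|P_EK(x)|\,dx\leqslant1+\varepsilon.
\end{equation}
\end{proposition}

\begin{proof}
Since $\rho$ is uniformly continuous, there are a probability density $g\in C_c^\infty(\R^n)$ and a non-negative $\rho_1\in C_c^\infty(\R^n)$ with $\int\rho_1<1$ such that $\rho_1(x-t)\geqslant\rho(x)$ for all $x$ and all $t\in{\rm supp}\,g$. Let $0<\tau<1$, and let $\beta$ be a smooth probability density supported in $\tau^3\B$. By Theorem \ref{thm:Yau} there is $u\in\mathcal P_n$ with $n!\det\cH u(x+iy)\geqslant\rho_1(x)\beta(y)$. Put $U=u*g\in\mathcal P_n$. As $\det^{1/n}$ is concave on positive Hermitian matrices,
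\begin{equation}\label{eq:lower}
n!\det\cH U(x+iy)\geqslant\rho(x)\beta(y).
\end{equation}

Lemma \ref{lem:gradient}, applied to $g$ and to its first derivatives, bounds $\nabla U$ and every second derivative of $U$ involving at least one $x$-variable. In view of \eqref{eq:Levi}, there is $A\geqslant1$, depending on $g$ but {\sl not on $\tau$}, such that
\begin{equation}\label{eq:A}
|\nabla_yU|\leqslant A,\qquad\Vert\cH U-D_y^2U\Vert\leqslant A\qquad\text{on }\C^n.
\end{equation}
Define
$$
\phi_x(y)=U(x+iy)+\frac A2|y|^2,\qquad K(x)={\rm conv}\,\nabla\phi_x(\tau^3\overline\B).
$$
By \eqref{eq:A}, $D^2\phi_x\geqslant\cH U>0$ as Hermitian matrices. So $\phi_x$ is convex, $\nabla\phi_x$ is injective and open, and $K(x)$ is a convex body depending continuously on $x$. By \eqref{eq:lower},
$$
n!\,|K(x)|\geqslant n!\int_{\tau^3\B}\det D^2\phi_x(y)\,dy\geqslant\rho(x),
$$
which is \eqref{eq:K1}.

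To prove \eqref{eq:K2}, assume that $\tau<1/(8A)$. Fix $x$ and $E$, and let $\psi$ be the restriction of $\phi_x(y)+\frac12|y|^2$ to $E$. On $\B$ we have $|\nabla\phi_x|\leqslant2A$. Hence convexity gives
$$
\phi_x(y)\geqslant\phi_x(0)+\langle\xi,y\rangle-4A\tau^3\qquad(y\in\R^n)
$$
for every $\xi\in\nabla\phi_x(\tau^3\overline\B)$, and therefore for every $\xi\in K(x)$. Since $4A\tau^3<\tau^2/2$, the function $\psi(y)-\langle\xi,y\rangle$ is larger on the sphere $|y|=\tau$ of $E$ than at the origin. It thus has a critical point in $E\cap\tau\B$. This shows that $P_EK(x)\subseteq\nabla\psi(E\cap\tau\B)$, whence
\begin{equation}\label{eq:proj}
|P_EK(x)|\leqslant\int_{E\cap\tau\B}\det D^2\psi(y)\,dy.
\end{equation}

Let $\lambda_1,\dots,\lambda_k>0$ be the eigenvalues of $D^2\psi(y)$. The matrix $\cH U(x+iy)|_E$ is positive, and by \eqref{eq:A} it differs from $D^2\psi(y)$ by at most $3A$ in norm. By Weyl's inequality its determinant is at least $\prod_l(\lambda_l-3A)_+$. Consequently,
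$$
\det D^2\psi-\dt_E\cH U\leqslant3A\sum_{l=1}^k\prod_{l'\ne l}\lambda_{l'}\leqslant3A\tau\det\big(D^2\psi+\tau^{-1}I\big).
$$
The last determinant is the Jacobian of $y\mapsto\nabla\psi(y)+y/\tau$. This map is injective and sends $E\cap\tau\B$ into the ball of radius $4A$ in $E$. Together with \eqref{eq:proj}, this yields
$$
|P_EK(x)|\leqslant\int_E\dt_E\cH U(x+iy)\,dy+3A(8A)^k\tau.
$$
Integrate over $x\in(x_0+E)\cap D$, and use \eqref{eq:Stokes} for $U$ and $\Lambda=x_0+E+iE$. The left-hand side of \eqref{eq:K2} is then at most $1+C\tau$, where $C$ depends only on $n$, $A$ and $D$. It remains to take $\tau$ small.
\end{proof}

\section{Local Kakeya--Brascamp--Lieb inequalities}\label{sec:local}

Fix $\chi\in C_c^\infty(2\B)$ equal to one on $\B$. If $B$ is $\delta$-close to $L$ on $2\B$, then
\begin{equation}\label{eq:extension}
L+B(0)+\chi\cdot(B-B(0)-L)
\end{equation}
agrees with $B$ on $\B$ and is $C_n\delta$-close to $L$ on all of $\R^n$. This allows us to apply Proposition \ref{prop:curved} to locally defined maps.

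\begin{proof}[Proof of Theorem \ref{thm:curved}]
Let $s=c_nA^{-2}$ with $c_n>0$ small. The set $V'$ is covered by $A^{C}$ balls $x_0+s\B$ with $x_0\in V'$, so it suffices to integrate over one of them. Write $dB_a(x_0)=T_aP_{E_a^\perp}$, where $E_a=\ker dB_a(x_0)$ and $\Vert T_a^{\pm1}\Vert\leqslant A$. Replace $B_a$ and $f_a$ by
$$
s^{-1}T_a^{-1}B_a(x_0+s\,\cdot)\qquad\text{and}\qquad f_a(sT_a\,\cdot).
$$
This preserves the kernels at corresponding points and changes all integrals by factors between $A^{-C}$ and $A^C$. The domain of integration becomes $\B$, and $B_a$ is now $2c_n$-close to $P_{E_a^\perp}$ on $2\B$. By \eqref{eq:extension} we may assume that it is $\frac12$-close on $\R^n$.

Let $\rho$ be a probability density on $\B$, smooth and positive on $\overline\B$. Theorem \ref{thm:Brenier} gives a convex $\phi$ with $|\nabla\phi|\leqslant1$ and $\det D^2\phi=|\B|\rho$. Put
$$
h_a(x)=f_a(B_ax)\,\dt_{\ker dB_a(x)}D^2\phi(x),\qquad G_j=\sum_{a\in\Omega_j}h_a.
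$$
Proposition \ref{prop:curved} with $r=R=1$ shows that $\int_\B G_j\leqslant CM_j$. Let $\Phi$ be the integrand in the theorem. By \eqref{eq:dualH}, and since $p_j/q\geqslant1$,
\begin{equation}\label{eq:sum}
(|\B|\rho)^{p-1}\Phi\leqslant\Big(\sum_\ba\prod_jh_{a_j}^{p_j/q}\Big)^q=\prod_j\Big(\sum_{a\in\Omega_j}h_a^{p_j/q}\Big)^q\leqslant\prod_jG_j^{p_j}.
\end{equation}
Lemma \ref{lem:fact} finishes the proof. If all $p_j$ equal $q$, the last step of \eqref{eq:sum} is an identity, and by Tonelli's theorem the argument applies to integrals over measure spaces.
\end{proof}

\begin{rmk}
The weight $\BL^{-2}$ cannot in general be replaced by $\BL^{-\alpha}$ with $\alpha<2$, whereas Corollary \ref{cor:BL} allows $\alpha=1$ for flat fibres. In the plane, with $p_1=p_2=1$, the quantity $\BL^{-1}$ is the sine of the angle between the fibres. Take $B_1x=x_2$, $B_2x=x_2-\lambda^{-2}\sin\lambda x_1$ and $f_1=f_2=\chi_{[-t,t]}$, with $\lambda$ large and $t\ll\lambda^{-2}$. The two tubes cross about $\lambda$ times in $\B$, at angles about $\lambda^{-1}$, in sets of area about $\lambda t^2$. The left-hand side is then of order $\lambda^{2-\alpha}t^2$, while $M_1M_2=4t^2$.
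\end{rmk}

For the sharp constant we transport $\rho$ to a truncated Gaussian.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\gamma_R=\int_{R\B}e^{-\pi|\xi|^2}d\xi$. Choose first $R\geqslant1$ and then $\eta\in(0,1)$ so that
$$
c:=\gamma_R^{1-p}\,e^{4\eta+2\pi\eta R^2}<1+\varepsilon.
$$
Take $T$, $T_j$ and $\bE$ from Lemma \ref{lem:position}. Extend the maps $B_a$ by \eqref{eq:extension}, and replace $B_a$ and $f_a$ by $T_j\circ B_a\circ T$ and $f_a\circ T_j^{-1}$. This change of variables multiplies the constant in the desired inequality and the Brascamp--Lieb constant by the same factor. Since $\BL(\bE)\geqslant1$, it is enough to prove the following, with $r=\max(1,\Vert T^{-1}\Vert)$: if $\delta$ is small and every $B_a$, $a\in\Omega_j$, is $\delta$-close to $P_{E_j^\perp}$ on $\R^n$, then
\begin{equation}\label{eq:goal}
\int_{r\B}\Phi\leqslant(1+\varepsilon)\prod_jM_j^{p_j},\qquad\text{where }\Phi=\prod_j\Big(\sum_{a\in\Omega_j}f_a\circ B_a\Big)^{p_j}.
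\end{equation}

By continuity there are compact neighbourhoods $\mathcal N_j$ of $E_j$ in the Grassmannians such that $\BL\leqslant e^{2\eta}$ on $\mathcal N_1\times\dots\times\mathcal N_m$. For small $\delta$ we have $\ker dB_a(x)\in\mathcal N_j$ for all $x$ and all $a\in\Omega_j$.

Let $\rho$ be a probability density on $r\B$, smooth and positive on the closure. By Theorem \ref{thm:Brenier} there is a convex $\phi$ with $|\nabla\phi|\leqslant R$ and $e^{-\pi|\nabla\phi|^2}\det D^2\phi=\gamma_R\,\rho$. Define
$$
g_j=e^{-\pi|P_{E_j}\nabla\phi|^2}\min_{E\in\mathcal N_j}\dt_ED^2\phi,\qquad G_j=g_j\sum_{a\in\Omega_j}f_a\circ B_a.
$$
Inequality \eqref{eq:dualH} and Lemma \ref{lem:position} give
$$
\prod_jg_j^{p_j}\geqslant e^{-\pi(p-1+2\eta)|\nabla\phi|^2}e^{-4\eta}(\det D^2\phi)^{p-1}\geqslant c^{-1}\rho^{p-1},
$$
so that $c^{-1}\Phi\rho^{p-1}\leqslant\prod_jG_j^{p_j}$. Proposition \ref{prop:curved} gives $\int_{r\B}G_j\leqslant e^{C\delta}M_j$, with $C$ depending only on $n$, $r$ and $R$. By Lemma \ref{lem:fact}, $\int_{r\B}\Phi\leqslant c\,e^{Cp\delta}\prod_jM_j^{p_j}$. This is \eqref{eq:goal} once $\delta$ is small enough.
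\end{proof}

\section{Affine invariant Kakeya--Brascamp--Lieb inequalities}\label{sec:affine}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $\Phi$ be the integrand in \eqref{eq:flat}. It is measurable, since the infimum can be taken over a countable dense set of bodies. Given $D$, $\rho$ and $\varepsilon$, let $K(x)$ be as in Proposition \ref{prop:flat}, and put
$$
G_j(x)=\sum_{a\in\Omega_j}|P_{E_a}K(x)|\,F_a(x).
$$
By \eqref{eq:scaling} we have $\sum_jp_jk_j=n(p-1)$. Testing the infimum on $|K(x)|^{-1/n}K(x)$ and using \eqref{eq:K1}, we obtain
$$
\Phi(x)\Big(\frac{\rho(x)}{n!}\Big)^{p-1}\leqslant\Phi(x)|K(x)|^{p-1}\leqslant\prod_jG_j(x)^{p_j}.
$$
Each $F_a$ is constant on the translates of $E_a$. So Fubini's theorem and \eqref{eq:K2} give $\int_DG_j\leqslant(1+\varepsilon)M_j/k_j!$. Apply Lemma \ref{lem:fact}, let $\varepsilon\to0$, and let $D$ increase to $\R^n$. This proves \eqref{eq:flat}.

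We now show that the constant is optimal. Take $w_1,\dots,w_N\in\R^n$, any $n$ of which are linearly independent, and probability densities $\theta_1,\dots,\theta_N$ on $\R$. For $I\subseteq\{1,\dots,N\}$ with $1\leqslant|I|\leqslant n$, put
\begin{equation}\label{eq:example}
E_I=\{w_i:i\in I\}^\perp,\qquad F_I(x)=|\wedge_{i\in I}w_i|\prod_{i\in I}\theta_i(\langle x,w_i\rangle).
\end{equation}
Then $F_I=f_I\circ P_{E_I^\perp}$ with $\Vert f_I\Vert_1=1$. Let $\Omega_j$ be a copy of the family of sets $I$ of cardinality $n_j$, so that $M_j=\binom N{n_j}$. Consider the zonotope
$$
Z(x)=\sum_{i=1}^N\theta_i(\langle x,w_i\rangle)\,[0,w_i].
$$
Its volume is $\sum_{|I|=n}F_I(x)$, and therefore $\int|Z(x)|\,dx=\binom Nn$.

Iterating $|K+[0,w]|=|K|+|w||P_{w^\perp}K|$ expresses the mixed volumes of $K$ and $Z(x)$ through projections of $K$. For $|K|=1$, this and the Alexandrov--Fenchel inequality (see \cite{Sch}) give
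$$
\sum_{|I|=n_j}|P_{E_I}K|\,F_I(x)=\binom n{n_j}V\big(K[k_j],Z(x)[n_j]\big)\geqslant\binom n{n_j}|Z(x)|^{n_j/n}.
$$
Thus $\Phi(x)\geqslant|Z(x)|\prod_j\binom n{n_j}^{p_j}$, and any admissible constant in \eqref{eq:flat} is at least
$$
\binom Nn\prod_j\binom n{n_j}^{p_j}\binom N{n_j}^{-p_j}.
$$
By \eqref{eq:scaling}, this tends to $\frac1{n!}\prod_j(n!/k_j!)^{p_j}$ as $N\to\infty$, which is the constant in \eqref{eq:flat}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BL}]
If $|K|=1$, then \eqref{eq:dualK} gives
$$
\BL(E_{a_1},\dots,E_{a_m})^{-1}\leqslant\prod_j|P_{E_{a_j}}K|^{p_j}.
$$
Arguing as in \eqref{eq:sum} with $h_a=|P_{E_a}K|F_a$, we see that the integrand of the corollary is at most that of \eqref{eq:flat}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lines}]
Take $m=1$, $E_a=\R v_a$ and $p=\frac n{n-1}$ in Theorem \ref{thm:flat}. Then $|P_{E_a}K|$ is the width of $K$ in the direction $v_a$. If $|K|=1$ and $|K_x|>0$, Minkowski's first inequality gives
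$$
\frac1n\sum_a|P_{E_a}K|\,F_a(x)=V(K_x[n-1],K)\geqslant|K_x|^{\frac{n-1}n},
$$
with equality when $K$ is a dilate of $K_x$. So the integrand of \eqref{eq:flat} is at least $n^{\frac n{n-1}}|K_x|$, and the second inequality follows.

If $v_{a_1},\dots,v_{a_n}$ are linearly independent, then $K$ lies in a parallelepiped of volume $\prod_j|P_{E_{a_j}}K|/|\wedge_jv_{a_j}|$. Take for $K$ the dilate of $K_x$ of volume one. The arithmetic-geometric mean inequality then gives
$$
|K_x|^{n-1}\geqslant\prod_j|P_{E_{a_j}}K|\,F_{a_j}(x)\geqslant|\wedge_jv_{a_j}|\prod_jF_{a_j}(x).
$$
This proves the first inequality. Its two integrands coincide when at most $n$ of the $F_a(x)$ are non-zero, because $K_x$ is then a parallelepiped or $|K_x|=0$.

In \eqref{eq:example}, choose $b_i$ so that no $n+1$ of the hyperplanes $\langle x,w_i\rangle=b_i$ meet, and let $\theta_i$ be supported sufficiently near $b_i$. At each $x$, at most $n$ of the numbers $\theta_i(\langle x,w_i\rangle)$ are non-zero, and hence at most $n$ of the $F_I(x)$ with $|I|=n-1$. If there are exactly $n$, they are the facet areas of the parallelepiped $Z(x)$. So both integrands equal $|Z(x)|$ everywhere. Both integrals are then $\binom Nn$, while $\sum_I\Vert f_I\Vert_1=\binom N{n-1}$. Letting $N\to\infty$ shows that the constant is optimal.

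Finally, Corollary \ref{cor:BL} and \eqref{eq:Finner} give $\kappa_n^{n-1}\leqslant n!$. If the $n$ families in \eqref{eq:Guth} coincide, the sum there is at least $n!$ times the largest of its terms. The optimality just proved then gives $\kappa_n^{n-1}\geqslant n!\cdot n!/n^n$.
\end{proof}

\section{Appendix}

For complex lines, Theorem \ref{thm:Yau} can be used directly, and the maximum in Corollary \ref{cor:lines} can be replaced by the full sum with no change in the constant.

\begin{thm}
Let $v_a\in\C^n$ be finitely many unit vectors, let $f_a\geqslant0$ be integrable on the complex hyperplane $v_a^\perp$, and put $F_a=f_a\circ P_{v_a^\perp}$. Then
$$
\int_{\C^n}\Big(\sum_{a_1<\dots<a_n}|\det(v_{a_1},\dots,v_{a_n})|^2\prod_{j=1}^nF_{a_j}\Big)^{\frac1{n-1}}\leqslant\Big(\frac{n!}{n^n}\Big)^{\frac1{n-1}}\Big(\sum_a\Vert f_a\Vert_1\Big)^{\frac n{n-1}},
$$
and the constant is best possible.
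\end{thm}

\begin{proof}
By the Cauchy--Binet formula, the inner sum is $\det Q$, where $Q=\sum_aF_av_av_a^*$. Given a non-negative $\rho\in C_c^\infty(\C^n)$ with $\int\rho<1$, take $u\in\mathcal P_n$ with $n!\det\cH u\geqslant\rho$, and put $G=\tr(Q\,\overline{\cH u})$. The quantity $v_a^*\,\overline{\cH u}\,v_a$ is the Laplacian of $u$ along the complex lines of direction $v_a$. Hence \eqref{eq:Stokes} gives $\int G=\sum_a\Vert f_a\Vert_1$. The arithmetic-geometric mean inequality gives $\rho\det Q\leqslant\frac{n!}{n^n}G^n$. Now apply Lemma \ref{lem:fact} on large balls, with $m=1$ and $p=\frac n{n-1}$.

For optimality, take $w_1,\dots,w_N\in\C^n$, any $n$ of which are linearly independent, and a probability density $\theta$ on $\C$. For $|I|=n-1$, let $v_I$ be a unit vector orthogonal to the $w_i$, $i\in I$, and let $F_I(z)=|\wedge_{i\in I}w_i|^2\prod_{i\in I}\theta(\langle z,w_i\rangle)$. Then $\Vert f_I\Vert_1=1$, and $Q$ is the adjugate of $\sum_i\theta(\langle z,w_i\rangle)w_iw_i^*$. So $(\det Q)^{1/(n-1)}$ is the determinant of the latter matrix, whose integral is $\binom Nn$. Since $\sum_I\Vert f_I\Vert_1=\binom N{n-1}$, it remains to let $N\to\infty$.
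\end{proof}

\end{document}
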